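\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lD}{\lambda_1(\mathbb{D})}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Pleijel's theorem on arbitrary planar domains]{Pleijel's theorem on arbitrary planar domains: a sharp universal bound and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Courant sharp eigenvalue $\mu_m$ of any planar domain of inradius $\rho$, with Neumann or Dirichlet boundary conditions, satisfies $\rho^2\mu_m\le C\log(m+1)$ with an absolute constant $C$. Consequently there are only finitely many such eigenvalues whenever the heat trace is finite, whether or not Weyl's law holds. In the Neumann case the logarithm is optimal, already for chain domains. We also construct a bounded planar domain with discrete Neumann spectrum and infinitely many Courant sharp eigenvalues, so Pleijel's theorem for free membranes is false in general.
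\end{abstract}

\maketitle

\section{Introduction}

Pleijel's theorem says that a membrane at high frequency, unlike a string, cannot have as many nodal domains as its position in the spectrum permits. We determine how far this depends on the shape of the membrane.

Let $\Omega\subset\R^2$ be a connected open set whose Neumann Laplacian, defined by its quadratic form on $H^1(\Omega)$, has discrete spectrum $\mu_1<\mu_2\le\cdots$. Nothing is assumed about $\pa\Omega$. We use the same notation for the Dirichlet Laplacian. If $u_m$ is any real eigenfunction for $\mu_m$ and $\nu(u_m)$ is the number of components of $\{u_m\ne0\}$, then $\nu(u_m)\le m$ by Courant's theorem. The difference $m-\nu(u_m)$ is the \emph{nodal deficiency}, and $\mu_m$ is \emph{Courant sharp} if the deficiency vanishes for some $u_m$.

Beck, Canzani and Marzuola \cite{BCM} considered chain domains, in which finitely many piecewise smooth regions are connected by thin necks. They bounded the Courant sharp Neumann eigenvalues in terms of five geometric constants, none of which sees the widths of the necks. This suggests that only the thick part of a domain should matter. Our first result shows that a single disc is enough. Write $\lD$ for the first Dirichlet eigenvalue of the unit disc, and $\gamma=4/\lD\approx0.692$.

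\begin{thm}\label{thm:main}
For every $\eps>0$ there is $C_\eps>0$ with the following property. Let $\Omega\subset\R^2$ be any domain with discrete Neumann, or Dirichlet, spectrum, and let $\mu_m>0$. Then
\begin{equation}\label{e:def}
m-\nu(u_m)\ge(1-\gamma-\eps)\frac{\mu_m}{4\pi}\,\big|\{x\in\Omega:\dist(x,\pa\Omega)>r\}\big|,\qquad r=C_\eps\sqrt{\frac{\log(m+1)}{\mu_m}}.
\end{equation}
In particular, there is an absolute constant $C$ such that every Courant sharp eigenvalue satisfies
\begin{equation}\label{e:log}
\rho^2\mu_m\le C\log(m+1),
\end{equation}
where $\rho$ is the inradius of $\Omega$.
\end{thm}

Let $\Theta(t)=\sum_m e^{-t\mu_m}$ be the heat trace.

\begin{cor}\label{cor:heat}
There are absolute constants $c,C>0$ such that every Courant sharp eigenvalue satisfies $\rho^2\mu_m\le C\log(1+\Theta(c\rho^2))$. If $\Theta(t)<\infty$ for all $t>0$, then
\[
\liminf_{m\to\infty}\frac{m-\nu(u_m)}{\mu_m}\ge(1-\gamma)\frac{|\Omega|}{4\pi},
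\]
and only finitely many eigenvalues are Courant sharp.
\end{cor}

The corollary applies to every bounded domain whose boundary is locally a H\"older graph. On such domains the Neumann counting function grows polynomially, although Weyl's law can fail \cite{NS}. In the Dirichlet case $\Theta(t)\le|\Omega|/(4\pi t)$, and we obtain $\rho^2\mu_m\le C\log(|\Omega|/\rho^2)$.

\begin{remark}
In a chain domain of \cite{BCM}, each neck is the image of a rectangle with bounded sides under a diffeomorphism that does not depend on its width. Neumann bracketing gives $m\le C'(1+\mu_m)$ uniformly in the widths. Thus \eqref{e:log} recovers the uniform bound on Courant sharp eigenvalues proved there.
\end{remark}

One might expect the logarithm in \eqref{e:log}, and with it the hypothesis on the heat trace, to be removable. They are not.

\begin{thm}\label{thm:sharp}
For the Neumann problem the following hold.
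\begin{enumerate}
\item There are $c>0$ and a sequence of chain domains, each containing a unit square, with Courant sharp eigenvalues $\mu_m\to\infty$ such that $\mu_m\ge c\log(m+1)$.
\item There is a bounded planar domain with discrete spectrum and infinitely many Courant sharp eigenvalues.
\end{enumerate}
\end{thm}

Our construction does not control the connectivity of these domains. We do not know whether the logarithm is needed for simply connected domains, or for Dirichlet conditions.

Since the proof of Theorem \ref{thm:main} takes place in one disc, it also applies to operators that degenerate arbitrarily at the boundary or at infinity. Let $A$ be a symmetric positive definite matrix, $b>0$ and $V\ge0$, all smooth in a domain $\Omega\subset\R^2$. The Neumann realization of $b^{-1}(-\operatorname{div}A\nabla+V)$ has as form domain the functions with $\int A\nabla\phi\cdot\nabla\phi+(V+b)\phi^2<\infty$. The Dirichlet realization uses the closure of $C_c^\infty(\Omega)$ in this space.

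\begin{thm}\label{thm:op}
If such a realization has finite heat trace for all $t>0$, then it has only finitely many Courant sharp eigenvalues.
\end{thm}

By the Golden--Thompson inequality, this covers $-\Delta+V$ on $\R^2$ for every smooth $V\ge0$ with $V(x)/\log|x|\to\infty$.

\subsection{Prior results}

Pleijel \cite{Pl} proved $\limsup\nu(u_m)/m\le\gamma$ for Dirichlet conditions, by combining the Faber--Krahn inequality with Weyl's law, and conjectured the same for free membranes. This was confirmed by Polterovich \cite{Po} for piecewise analytic boundaries, by L\'ena \cite{Le} for $C^{1,1}$ boundaries, in \cite{BCM} for chain domains, and by De Ponti, Farinelli and Violo \cite{DFV} for uniform domains. The constant $\gamma$ is not optimal \cite{Bo}, and we do not try to improve it.

Geometric bounds on Courant sharp eigenvalues are given in \cite{BH,vdBG} for Dirichlet conditions and in \cite{GL,BCM,GHLS} for Neumann and Robin conditions. They all require quantitative information about $\pa\Omega$. Charron and L\'ena \cite{CL} treat Schr\"odinger operators under growth assumptions on the potential. Frank and Helffer \cite{FH} treat weakly degenerate operators and leave strong degeneracy open, the restriction coming from their use of Weyl asymptotics. For degeneration at the boundary of a planar domain, with smooth coefficients and finite heat trace, Theorem \ref{thm:op} gives finiteness of the Courant sharp spectrum without that restriction. It does not give the bound $\gamma$ on the ratio.

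These works compare two global counts. We instead estimate their difference locally. The description of the nodal deficiency as a Morse index goes back to Berkolaiko, Kuchment and Smilansky \cite{BKS}, and our Lemma \ref{lem:def} is the elementary half of the index formulas in \cite{CJM,BCCM}. Other borrowed ideas are credited where they are used.

\section{Strategy and ingredients for the proof of Theorem \ref{thm:main}}\label{sec:strategy}

\subsection{The nodal deficiency}

Let $\mathcal H$ be $H^1(\Omega)$ or $H^1_0(\Omega)$, let $u=u_m$, and put
\[
Q(\phi,\psi)=\int_\Omega\nabla\phi\cdot\nabla\psi-\mu_m\phi\psi,\qquad Q(\phi)=Q(\phi,\phi).
\]
The maximal dimension $\ind Q$ of a subspace on which $Q$ is negative definite is the number of eigenvalues below $\mu_m$. Thus $\ind Q\le m-1$.

Let $\chi$ be Lipschitz and equal to $1$ outside a compact subset of $\Omega$, and let $D$ be a component of $\{\chi u\neq0\}$. The function $\chi u\one_D$ is locally Lipschitz, has gradient $\one_D\nabla(\chi u)$, and is dominated by a multiple of $|u|$. Hence it belongs to $\mathcal H$. Testing the equation with $\chi^2u\one_D$ gives
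\begin{equation}\label{e:loc}
Q(\chi u\one_D)=\int_Du^2|\nabla\chi|^2.
\end{equation}
In particular, $Q$ vanishes on the span of the functions $u\one_D$, with $D$ a nodal domain.

\begin{lem}\label{lem:def}
Let $E\subset\mathcal H$ be a subspace on which $Q$ is negative definite. Suppose that $Q(\phi,u\one_D)=0$ for all $\phi\in E$ and all nodal domains $D$. Then $\ind Q\ge\nu(u)-1+\dim E$, and so $m-\nu(u)\ge\dim E$.
\end{lem}

\begin{proof}
Let $S$ be spanned by all but one of the $u\one_D$. For $\phi\in E$ and $f\in S$ we have $Q(\phi+f)=Q(\phi)$, and the sum $E+S$ is direct. If its dimension exceeded $\ind Q$, some $\phi+f\ne0$ would be orthogonal to all eigenfunctions with eigenvalue below $\mu_m$. Then $Q(\phi+f)\geq0$, so $\phi=0$ and $f$ is an eigenfunction. This contradicts unique continuation, as $f$ vanishes on a nodal domain.
\end{proof}

\subsection{Outline of the proof}

Write $B_r=B(0,r)$ and fix $0<\eps<\frac1{20}$. Until Section \ref{sec:proof} we assume that $\overline B_1\subset\Omega$, and that on this disc the integrand of $Q$ is $\nabla\phi\cdot\nabla\psi-p\phi\psi$, where $p$ is smooth and
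\begin{equation}\label{e:p}
(1-\eps)\mu\le p\le\mu,\qquad|\nabla p|\le\mu.
\end{equation}
For the Laplacian, $p\equiv\mu=\mu_m$. A variable $p$ is needed only for Theorem \ref{thm:op}. Constants $c,C$ are absolute, constants $c_\eps,C_\eps$ depend only on $\eps$, and $\mu$ is assumed large in terms of $\eps$.

\begin{prop}[Deficiency produced by one disc]\label{prop:local}
If $\mu\ge C_\eps\log(m+1)$, there is a space $E$ as in Lemma \ref{lem:def}, consisting of functions supported in $B_1$, with $\dim E\ge(1-\gamma-C\eps)\mu/4$.
\end{prop}

The disc carries about $\mu/4$ negative directions for $Q$, and each nodal domain that enters it imposes a linear condition. There may be far more conditions than directions. However, if $|\nabla u|$ on the relevant nodal lines is much larger near $\pa B_1$ than inside, the condition can be met by a negligible correction near $\pa B_1$. In Section \ref{sec:flux} we use a spanning forest to isolate the remaining conditions. Each of them either uses up the Faber--Krahn area or forces $u$ to grow doubly exponentially in $\mu$. Section \ref{sec:growth} shows that such growth requires $m\ge e^{c_\eps\mu}$.

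\subsection{Two analytic tools}

Let $Z=\{u=0\}\cap B_1$. Locally, $Z$ is a finite union of smooth arcs. The singular points, where $u=|\nabla u|=0$, are isolated, and an even number of arcs ends at each of them \cite{Ch}. Following Dong \cite{Do}, to whom the next lemma is due for eigenfunctions on surfaces, we set
\[
q=|\nabla u|^2+\tfrac\mu2u^2,\qquad h=\tfrac12\log q.
\]
On $Z$ we have $h=\log|\nabla u|$.

\begin{lem}\label{lem:dong}
There is an absolute constant $C_0$ such that $h+C_0\mu|x-x_0|^2$ is subharmonic in $B_1$ for every $x_0$.
\end{lem}

\begin{proof}
Let $T$ be the trace-free part of $D^2u$. Then $|T\nabla u|^2=\frac12|T|^2|\nabla u|^2$, and $\Delta u=-pu$ gives
\[
\nabla q=2T\nabla u+(\mu-p)u\nabla u,\qquad\Delta q\ge2|T|^2-C\mu q.
\]
Hence $q\Delta q-|\nabla q|^2\ge\mu u^2|T|^2-C\mu|u||T|q-C\mu q^2\ge-C'\mu q^2$. So $\Delta h\geq-C'\mu$ away from the isolated points where $h=-\infty$.
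\end{proof}

The second tool combines the Faber--Krahn inequality with Carleman's method of estimating growth circle by circle. It is important that the exponent is $\mu$ and not $\sqrt\mu$.

\begin{lem}\label{lem:thin}
Let $\frac35\le a\le1$. Let $v\ge0$ be Lipschitz on $B_a$, with $\Delta v+\mu v\ge0$ weakly and $|\{v>0\}|\le(1-\eps)\pi\lD/\mu$. Then
\[
\sup_{B_{a-\eps/2}}v\le e^{-c_\eps\mu}\sup_{B_a}v.
\]
\end{lem}

\begin{proof}
For Lipschitz $\chi$ vanishing on $\pa B_a$ we have $\int|\nabla(\chi v)|^2\le\mu\int\chi^2v^2+\int|\nabla\chi|^2v^2$. By Faber--Krahn, $\mu\int\chi^2v^2\le(1-\eps)\int|\nabla(\chi v)|^2$. Therefore
\begin{equation}\label{e:cacc}
\eps\int|\nabla(\chi v)|^2\le\int|\nabla\chi|^2v^2.
\end{equation}
Let $\theta=8\pi\lD/(\eps\mu)$. Let $X$ be the set of $r\in(a-\frac{3\eps}8,a-\frac\eps8)$ for which $\{v>0\}\cap\pa B_r$ has length at most $\theta$. By Chebyshev's inequality $|X|\ge\eps/8$. On each of these circles, the tangential derivative satisfies $\int|\pa_\tau v|^2\ge(\pi/\theta)^2\int v^2$.

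Put $\kappa=\sqrt{\eps/2}\,\pi/\theta$. Take $\chi$ radial, equal to $\exp(\kappa|X\cap(r,a)|)$ for $r\le a-\frac\eps8$, and then decreasing linearly from $1$ to $0$. The radii in $X$ contribute to the right side of \eqref{e:cacc} at most half of the left side. Hence $\mu\int\chi^2v^2\le\int|\nabla(\chi v)|^2\le C_\eps\sup v^2$. On $B_{a-3\eps/8}$ we have $\chi\ge e^{\kappa\eps/8}$, and $\kappa=c_\eps\mu$. The mean value inequality on discs of radius $\mu^{-1/2}$ finishes the proof.
\end{proof}

\section{Estimates on the growth of the eigenfunction}\label{sec:growth}

In the plane, the order of vanishing of an eigenfunction is bounded by its index \cite{Ch}, and local growth is reflected in sign changes \cite{NPS}. We need a version of these principles that uses no information about $\Omega$.

\begin{prop}[Growth is bounded by the index]\label{prop:growth}
We have
\[
\max_{\overline B_{1-\eps}}|u|\le\exp\big(C\eps^{-1}(m^2+\mu)\big)\max_{\overline B_{1/2}}|u|.
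\]
\end{prop}

\begin{proof}
Let $n=2m+n_0$ and $R=\kappa n$, where $n_0,\kappa$ are large absolute integers. Put $\Lambda=R^2+\mu$ and $\Phi(x)=\Lambda/(1-|x|^2)$, and let $x_*$ maximize $\log|u|-\Phi$ in $B_1$. If $|x_*|\le\frac12$, the claim follows. We suppose that $|x_*|>\frac12$ and show that $\ind Q\ge m$, a contradiction.

\emph{Step 1: $u$ resembles an exponential near $x_*$.} This step imitates the Wiman--Valiron method \cite{Ha}. Let $d=1-|x_*|^2$ and $a=|\nabla\Phi(x_*)|\ge\Lambda/d^2$, and rotate so that $\nabla\Phi(x_*)=(a,0)$. On $B(x_*,d/4)$ we have $|D^2\Phi|\le C\Lambda/d^3$. Also $R/a\le d/4$ and $\Lambda R^2/(d^3a^2)\le1$. By Taylor's formula, $U(z)=u(x_*+z/a)/u(x_*)$ satisfies, for $z=z_1+iz_2$ with $|z|\le R$,
\[
|U|\le Ce^{z_1},\qquad|\Delta U|\le R^{-2}|U|,\qquad\nabla U(0)=(1,0).
\]
By interior estimates, $g=2e^{-z}\pa_zU$ obeys $|g|\le C$ and $|\bar\pa g|\le CR^{-2}$ for $|z|\le R-1$. Since $g(0)=1$, the Cauchy--Pompeiu formula gives $|g-1|\le C(1+|z|)/R$ for $|z|\le R/2$. This controls $\nabla(U-\Re e^z)$. Integrating from $z-n$ to $z$, and taking $n_0,\kappa$ large, we find
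\begin{equation}\label{e:exp}
|U-\Re e^z|+|\nabla(U-\Re e^z)|\le\tfrac1{100}e^{z_1},\qquad|z|\le5n.
\end{equation}

\emph{Step 2: a slit produces many components.} We work in the coordinate $z$ and normalize $u(x_*)=1$. Let $K=\{-n\}\times[-1,n\pi+1]$ and $\chi=\min(1,\dist(\cdot,K))$. For $0\le j\le n$, the function $U$ has sign $(-1)^j$ on the segment $(-n,1]\times\{j\pi\}$. Let $D_j$ be the component of $\{\chi u\ne0\}$ in $\Omega$ containing this segment.

Consecutive terms of $D_0,\dots,D_n$ differ. The sequence also has no subsequence $D,D',D,D'$ with $D\ne D'$. Otherwise two disjoint arcs in $\R^2\setminus K$ would have interlaced endpoints on the same side of $K$. A sequence on $N$ symbols with these two properties has length at most $2N-1$, by the elementary bound for Davenport--Schinzel sequences of order two. So there are at least $n/2+1$ distinct $D_j$.

\emph{Step 3: negative directions.} Let $f$ be a linear combination of the functions $\chi u\one_{D_j}$. Let $c_j$ be its coefficient on $D_j$, and require $c_0=0$. These $f$ form a space of dimension at least $n/2\ge m$. By \eqref{e:loc} and \eqref{e:exp},
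\[
Q(f)\le Cne^{-2n}\max_jc_j^2\le Cn^2e^{-2n}\sum_{j=1}^n(c_j-c_{j-1})^2.
\]
By \eqref{e:exp}, the nodal set in the rectangle $(-1,1)\times((j-1)\pi,j\pi)$ is a single graph, lying in $\{|\cos z_2|\le\frac1{100}\}$. It separates $D_{j-1}$ from $D_j$. Let $\psi_j\ge0$ be translates of one smooth function, supported in these rectangles and equal to $1$ where $|z_1|\le\frac12$ and $|\cos z_2|\le\frac12$. By Green's formula, $\beta_j=Q(f,\psi_j)$ satisfies $|\beta_j|\ge c|c_j-c_{j-1}|$. With $t=\|\nabla\psi_1\|_2^{-2}$ and $n_0$ large,
\[
Q\Big(f-t\sum_j\beta_j\psi_j\Big)\le Q(f)-t\sum_j\beta_j^2<0\qquad\text{for }f\ne0.
\]
The function on the left depends linearly on $f$, so $\ind Q\ge m$.
\end{proof}

Set $a_j=1-(7-j)\eps$ for $0\le j\le6$, and $H=\max_{\overline B_{a_5}}h$. By Proposition \ref{prop:growth} and the interior gradient estimate,
\begin{equation}\label{e:L}
\max_{\overline B_{1/2}}h\ge H-L,\qquad\text{where }L=C_\eps(m^2+\mu)\ge\mu.
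\end{equation}
From now on we assume $\mu\ge C_\eps\log(m+1)$. By enlarging this last constant, we may make $\mu^{-1}\log L$ as small as we wish in terms of $\eps$.

\begin{lem}\label{lem:cons}
The length of $Z\cap B_{a_0}$ is at most $C_\eps L$. Moreover, with $L_1=C_\eps L\log L$,
\begin{equation}\label{e:floor}
h^*(x):=\max_{\overline B(x,L^{-6})}h\ge H-L_1\qquad\text{for }|x|\le a_4.
\end{equation}
\end{lem}

\begin{proof}
The function $v=h-H+C_0\mu(|x|^2-1)$ is subharmonic and nonpositive in $B_{a_5}$. It is at least $-CL$ at some point of $\overline B_{1/2}$. Seen from that point, $\overline B(x,L^{-6})$ has harmonic measure at least $c_\eps/\log L$ in $B_{a_5}$. The maximum principle gives \eqref{e:floor}.

The Riesz decomposition of $v$ gives $\int_{B_{a_1}}|\nabla h|\le C_\eps L$. As in \cite{Do}, the field $Y=\nabla u/\sqrt q$ is a unit normal on $Z$, with $|Y|\le1$ and $|\operatorname{div}Y|\le\sqrt{2\mu}+|\nabla h|$. Take a cutoff $\chi\geq0$ supported in $B_{a_1}$ and equal to $1$ on $B_{a_0}$. The divergence theorem yields $2\int_Z\chi=-\int\operatorname{sgn}(u)\operatorname{div}(\chi Y)\le C_\eps L$.
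\end{proof}

\section{Estimates on the flux across the nodal set}\label{sec:flux}

We call the components of $B_1\setminus Z$ \emph{cells}. If $G$ is a union of cells, let $\Gamma_G$ be the set of nonsingular points of $Z$ having $G$ on exactly one side. For Lipschitz $\phi$ with compact support in $B_1$,
\begin{equation}\label{e:flux}
\ell_G(\phi):=\int_G\nabla u\cdot\nabla\phi-pu\phi=\int_{\Gamma_G}\pm\,\phi\,|\nabla u|\,ds,
\end{equation}
with a sign that is constant along each arc. The orthogonality required in Lemma \ref{lem:def} holds if $\ell_U(\phi)=0$ for every cell $U$.

\subsection{Good points}

A point $x\in Z\cap\overline B_{a_4}$ is \emph{good} if $h^*(x)\le h(x)+1$. The good points form a compact set. At a good point, the gradient estimate for $\nabla u$ gives $|D^2u|\le CL^6|\nabla u(x)|$ on $B(x,\frac12L^{-6})$. Hence
\begin{equation}\label{e:good}
|\nabla u-\nabla u(x)|\le\tfrac1{10}|\nabla u(x)|\quad\text{on }B(x,s),\qquad s:=L^{-7}.
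\end{equation}
In particular, $Z\cap B(x,s)$ is a single arc through $x$, separating two cells.

\begin{lem}\label{lem:move}
Let $G$ be a union of cells and $x\in\Gamma_G\cap\overline B_{a_3}$. There is a good point $x'\in\Gamma_G$ with $|x'-x|\le\eps$ and $|\nabla u(x')|\ge|\nabla u(x)|$.
\end{lem}

\begin{proof}
Suppose that $y\in\Gamma_G\cap\overline B_{a_4}$ is not good, and let $d=L^{-2}$. An even number of arcs of $\Gamma_G$ ends at each singular point. Also $Z\cap B(y,d)$ contains no Jordan curve, because $\lD/d^2>\mu$. So $\overline{\Gamma_G}$ contains a path $K\subset\overline B(y,d)$ from $y$ to $\pa B(y,d)$. Let $A=\max_Kh$.

By Beurling's projection theorem \cite[Ch.~III]{GM}, the harmonic measure of the circle in $B(y,d)\setminus K$, at distance $r$ from $y$, is at most $2\sqrt{r/d}$. Lemma \ref{lem:dong} and $C_0\mu d^2\le\frac18$ then give
\[
h^*(y)\le A+\tfrac18+2L^{-2}(H-A).
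\]
Together with \eqref{e:floor}, this implies $H-A\le2L_1$. Substituting back, $A\ge h^*(y)-\frac12>h(y)+\frac12$. The maximum $A$ is attained at a nonsingular point, hence at a point of $\Gamma_G$.

Starting from $x$, repeat this move until a good point is reached. After the first move $h\ge H-2L_1$, and each move raises $h$ by at least $\frac12$. So there are at most $4L_1+1$ moves. Their total length is at most $(4L_1+1)L^{-2}\le\eps$, which also keeps us in $\overline B_{a_4}$.
\end{proof}

\subsection{Classification of the conditions}

Give a good point $x$ the weight
\[
w(x)=\begin{cases}L^{17}|\nabla u(x)|,&|x|\le a_1,\\ |\nabla u(x)|,&|x|>a_1.\end{cases}
\]
Join two cells by an edge $e$ if some good point separates them. Let $x_e$ be such a point of maximal weight, and set $w(e)=w(x_e)$. By \eqref{e:good} the points $x_e$ are $s$-separated, so there are at most $CL^{14}$ edges. Let $\mathcal T$ be a spanning forest of maximal total weight. Exchanging edges shows:
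\begin{equation}\label{e:cycle}
\begin{gathered}
\text{if a good point $x$ separates $U$ from $U'$, then $U$ and $U'$ are joined}\\
\text{by a path in $\mathcal T$ all of whose edges have weight at least $w(x)$.}
\end{gathered}
\end{equation}
An edge $e\in\mathcal T$ is \emph{inner} if $|x_e|\le a_1$, and \emph{outer} otherwise.

\begin{prop}[Number of inner edges]\label{prop:inner}
There are at most $\mu/((1-\eps)\lD)$ inner edges.
\end{prop}

\begin{proof}
Delete the inner edges from $\mathcal T$, and consider the resulting components that are incident to a deleted edge. There are at least as many of these as there are inner edges. Let $G$ be the union of the cells of one of them. It suffices to show that $|G|>(1-\eps)\pi\lD/\mu$. Suppose not.

Let $e$ be the heaviest inner edge incident to $G$, and let $W=w(e)$. A path in $\mathcal T$ can leave $G$ only through an inner edge incident to $G$. So Lemma \ref{lem:move} and \eqref{e:cycle} give
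\begin{equation}\label{e:W}
h\le\log W\qquad\text{on }\overline{\Gamma_G}\cap\overline B_{a_3}.
\end{equation}
Let $\tau$ solve $-\Delta\tau=4C_0\mu\one_G$ in $B_1$ with zero boundary values. The Green function is uniformly square integrable, so $0\le\tau\le C\mu|G|^{1/2}\le C\sqrt\mu$. By Lemma \ref{lem:dong}, $h-\tau$ is subharmonic in the interior $G^*$ of $\overline G$. The boundary of $G^*$ in $B_1$ lies in $\overline{\Gamma_G}$. Hence, by \eqref{e:W},
\[
v=(h-\tau-\log W)_+\one_{G^*}
\]
is Lipschitz and subharmonic in $B_{a_3}$. As $x_e$ is good, \eqref{e:floor} gives $v\le H-\log W\le L_1$. By Lemma \ref{lem:thin}, $v\le e^{-c_\eps\mu}L_1\le1$ on $B_{a_2}$. Consequently
\[
|u|\le e^h\le We^{C\sqrt\mu}\qquad\text{on }G\cap B_{a_2}.
\]

Now apply Lemma \ref{lem:thin} a second time, to $|u|\one_G$ on $B_{a_2}$. One side of the nodal arc through $x_e$ lies in $G$. On that side, by \eqref{e:good}, $|u|$ reaches the value $\frac14s|\nabla u(x_e)|=\frac14L^{-24}W$ within $B(x_e,s)$. Thus
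\[
\tfrac14L^{-24}\le e^{-c_\eps\mu+C\sqrt\mu},
\]
which is false when $\mu^{-1}\log L$ is small.
\end{proof}

For $e\in\mathcal T$, removing $e$ splits its tree in two. Let $G_e$ be the union of the cells in one of the two parts, and write $\ell_e=\ell_{G_e}$.

\begin{prop}[Cost of the outer edges]\label{prop:outer}
Let $\phi$ be Lipschitz and supported in $\overline B_{a_0}$. There is a Lipschitz function $\tilde\phi$, compactly supported in $B_1$ and depending linearly on $\phi$, such that
\[
\|\tilde\phi-\phi\|_{H^1}\le C_\eps L^{-2}\|\phi\|_\infty.
\]
It satisfies $\ell_e(\tilde\phi)=0$ for every outer edge $e$, and $\ell_G(\tilde\phi)=0$ whenever $G$ is the union of the cells of a whole tree of $\mathcal T$.
\end{prop}

\begin{proof}
Let $e$ be outer and $x\in\Gamma_{G_e}\cap B_{a_0}$. The good point $x'$ of Lemma \ref{lem:move} lies in $\overline B_{a_1}$, and the path joining the two cells it separates passes through $e$. By \eqref{e:cycle}, $L^{17}|\nabla u(x)|\le w(x')\le|\nabla u(x_e)|$. So \eqref{e:flux} and Lemma \ref{lem:cons} give
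\[
|\ell_e(\phi)|\le C_\eps L^{-16}|\nabla u(x_e)|\,\|\phi\|_\infty.
\]
The functions $\psi_e=(1-2|\cdot-x_e|/s)_+$ are nonzero on disjoint discs and have bounded $H^1$ norms. By \eqref{e:good}, $|\ell_e(\psi_e)|\ge cs|\nabla u(x_e)|$. For any other $e'\in\mathcal T$ we have $\ell_{e'}(\psi_e)=0$, because both ends of $e$ lie in $G_{e'}$ or both lie outside it. Set
\[
\tilde\phi=\phi-\sum_{e\text{ outer}}\frac{\ell_e(\phi)}{\ell_e(\psi_e)}\psi_e.
\]
There are at most $CL^{14}$ coefficients, each of size at most $C_\eps L^{-9}\|\phi\|_\infty$. This gives the norm estimate.

Finally, if $G$ comes from a whole tree, then $\Gamma_G$ contains no good point. So it misses the supports of the $\psi_e$ and, by Lemma \ref{lem:move}, the disc $\overline B_{a_3}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $F$ be spanned by the Dirichlet eigenfunctions of $B_{a_0}$ with eigenvalue at most $(1-2\eps)\mu$. Weyl's law for the disc gives $\dim F\ge(1-C\eps)\mu/4$. For $\phi\in F$ we have $Q(\phi)\le-\eps\mu\|\phi\|_2^2$. The heat kernel bound $(4\pi t)^{-1}$ at $t=1/\mu$ gives $\|\phi\|_\infty\le C\sqrt\mu\|\phi\|_2$. So $\|\tilde\phi-\phi\|_{H^1}\le C_\eps L^{-3/2}\|\phi\|_2$, and $Q(\tilde\phi)<0$ for $\phi\ne0$.

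Let $E$ consist of those $\tilde\phi$, with $\phi\in F$, for which $\ell_e(\tilde\phi)=0$ for all inner edges $e$. The indicator of a cell is a linear combination of the indicators of its tree and of the sets $G_e$. Hence $\ell_U=0$ on $E$ for every cell $U$. By Proposition \ref{prop:inner}, $\dim E\ge(1-\gamma-C\eps)\mu/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By scaling, a closed disc $B\subset\Omega$ of radius $R$, with $\mu_mR^2\ge C_\eps\log(m+1)$, supports a space as in Lemma \ref{lem:def} of dimension at least $(1-\gamma-C\eps)\mu_m|B|/(4\pi)$. Taking one disc and a fixed small $\eps$ proves \eqref{e:log}.

The spaces attached to disjoint discs are $Q$-orthogonal, so their dimensions add. In a grid of side $r/2$, the squares meeting $\{x\in\Omega:\dist(x,\pa\Omega)>r\}$ lie in $\Omega$. Each square contains finitely many disjoint closed discs, of radii at least $c_\eps r$, filling a fraction $1-\eps$ of its area. Summing over these discs and renaming $\eps$ gives \eqref{e:def}.
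\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
Since $me^{-t\mu_m}\le\Theta(t)$, we have $\log(m+1)\le t\mu_m+\log(1+\Theta(t))$. Inserting this in \eqref{e:log} with $t=\rho^2/(2C)$ gives the first claim. If $\Theta$ is always finite, then $\log(m+1)=o(\mu_m)$, so $r\to0$ in \eqref{e:def}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:op}]
Identity \eqref{e:loc} holds with $A\nabla\chi\cdot\nabla\chi$ in place of $|\nabla\chi|^2$. Outside the disc, Sections \ref{sec:strategy}--\ref{sec:flux} used only this identity, unique continuation and the planarity of $\Omega$.

Take isothermal coordinates near a point of $\Omega$, in which the matrix of the form is $\sigma\,\mathrm{Id}$. The substitution $\phi\mapsto\sqrt\sigma\,\phi$ puts $Q$ locally in the form $\int\nabla\phi\cdot\nabla\psi-p\phi\psi$, and restores \eqref{e:loc} there. Here $p=\mu_mb_1-V_1$, with $b_1>0$ and $V_1$ smooth and independent of $m$. Fix a small $\eps$, and rescale a sufficiently small disc to $B_1$. Then \eqref{e:p} holds for large $m$, with $\mu$ a fixed multiple of $\mu_m$. As $\log(m+1)=o(\mu_m)$, Proposition \ref{prop:local} gives $m-\nu(u_m)\to\infty$.
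\end{proof}

\section{Construction of Courant sharp eigenfunctions}

We first build a solution with point sources on the boundary, whose flux conditions remove all negative directions. We then replace the sources by thin resonators, one for each nodal domain that contains a source. Green functions arise in a similar way as limiting profiles on dumbbells in \cite{BCM2}. Prescribing nodal sets by Runge approximation follows the approach of Enciso and Peralta-Salas \cite{EP}.

A \emph{polygon} $P$ is a bounded Lipschitz domain bounded by finitely many analytic arcs. A \emph{free segment} is an open segment $I\subset\pa P$ of the $x$-axis, without vertices, such that $I\times(0,1]$ misses $\overline P$. Fix such $P$ and $I$, and a number $\mu>0$ outside the Neumann spectrum of $P$. Let $Q_P(\phi)=\int_P|\nabla\phi|^2-\mu\phi^2$, and let $\mathcal R$ be the Neumann resolvent $(-\Delta-\mu)^{-1}$.

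\subsection{Solutions with point sources}

For $\xi\in I$ define the Green function $\mathcal G_\xi$ by $\int_P\mathcal G_\xi\psi=(\mathcal R\psi)(\xi)$. It is continuous on $\overline P\setminus\{\xi\}$, solves the Neumann problem there, and tends to $+\infty$ at $\xi$.

\begin{defn}
A \emph{source solution} is a nonempty finite sum $u=\sum_sc_s\mathcal G_{\xi_s}$ with distinct $\xi_s\in I$ and $c_s\ne0$. It is \emph{regular} if $u\neq0$ at the vertices and $\nabla u\ne0$ on the zero set of $u$ in $\overline P$. It is \emph{pinned} if it has disjoint nodal arcs $\mathcal C_1,\dots,\mathcal C_n$ such that:
\begin{enumerate}
\item each $\mathcal C_j$ divides $P$ in two, avoids the vertices and sources, and has $\nabla u\ne0$ along it, endpoints included;
\item $Q_P$ is coercive on the common kernel in $H^1(P)$ of the functionals $\ell_j(\phi)=\int_{\mathcal C_j}\phi|\nabla u|$.
\end{enumerate}
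\end{defn}

Condition (2) says that $Q_P+C\sum\ell_j^2$ is coercive on $H^1(P)$ for some $C$. It is therefore stable under small changes of the $\ell_j$ in $H^1(P)^*$. The functional $\phi\mapsto\int_{\mathcal C}\phi g$ depends continuously, in that norm, on the arc $\mathcal C$ in $C^1$ and on $g$ in $L^2$. By the Neumann condition, the $\mathcal C_j$ meet $\pa P$ orthogonally. So being pinned is stable under perturbations of $u$ that are small in $C^1$ near the arcs.

\begin{lem}\label{lem:runge}
A pinned source solution exists.
\end{lem}

\begin{proof}
List the rational horizontal closed segments in $P$, each infinitely often, and shift them vertically by amounts tending to zero so that they become disjoint. The averages over the resulting segments $\sigma_1,\sigma_2,\dots$ separate the points of $H^1(P)$. For some $n$, we have $Q_P(\phi)\ge\frac12\|\phi\|_{H^1}^2$ whenever the first $n$ averages vanish. Indeed, normalized counterexamples would tend to zero weakly in $H^1$, hence in $L^2$, and then $Q_P\to1$.

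Join $\sigma_1,\dots,\sigma_n$ to $I$ by disjoint paths, and thicken these into disjoint Jordan regions, each attached to $I$ along an interval. We arrange that the boundary in $P$ of the $j$-th region is a smooth arc $\mathcal C_j\supset\sigma_j$, vertical near its ends. Choose a smooth $g_j>0$ on $\mathcal C_j$, constant near the ends and close in $L^2$ to $\one_{\sigma_j}$.

Reflection in the $x$-axis completes $\mathcal C_j$ to a closed immersed curve. Replacing its parametrization and $g_j$ by Fej\'er means makes both analytic and preserves the symmetry. The Cauchy--Kovalevskaya theorem now gives a solution $u_0$ of $\Delta u_0+\mu u_0=0$ near the arcs, with Cauchy data $(0,g_j)$ on $\mathcal C_j$. By symmetry it satisfies the Neumann condition near their ends.

Let $N\subset\overline P$ be a thin closed neighborhood of the arcs, so that every component of $P\setminus N$ borders an interval of $I$. Suppose $f\in L^2(N)$ is orthogonal to $\mathcal G_\xi$ for all $\xi\in I\setminus N$. Then $\zeta=\mathcal Rf$ has zero Cauchy data on $I\setminus N$, so it vanishes on $P\setminus N$. Hence $\int fu_0=\int_N\nabla\zeta\cdot\nabla u_0-\mu\zeta u_0=0$. Thus $u_0$ is a limit in $L^2(N)$ of source solutions. By reflection and interior estimates, the convergence is in $C^1$ near the arcs.
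\end{proof}

On the square we can count the sources.

\begin{lem}\label{lem:square}
Let $P=(0,1)\times(-1,0)$, let $I$ be its top side, and let $\mu\in\pi^2(\mathbb N+\frac12)$ be large. There is a pinned source solution with at most $C\mu$ arcs and at most $e^{C\mu}$ sources.
\end{lem}

\begin{proof}
Let $K=\lceil C_1\sqrt\mu\rceil$, $n=K^2$, and $x_j=(j-\frac12)/n$ for $1\le j\le n$. Divide $P$ into $n$ squares of side $1/K$. Each column contains $K$ squares and $K$ of the lines $\{x=x_j\}$. Match them bijectively, and let $\sigma_j$ be the part of the $j$-th line in its square. Suppose that each $\ell_j$ is within $1/K$, in $H^1(P)^*$, of the average over $\sigma_j$. The Poincar\'e inequality on the small squares gives $\|\phi\|_2^2\le CK^{-2}\|\phi\|_{H^1}^2$ on the common kernel of the $\ell_j$. For $C_1$ large, $Q_P$ is coercive there.

Taking a Fej\'er mean and adding $K^{-3}$, we find $g_j(y)=\sum_lb_{jl}\cos(l\pi y)\ge K^{-3}$, of degree at most $K^C$ and within $K^{-2}$ of $K\one_{\sigma_j}$ in $L^2$. On the strip $|x-x_j|<\frac1{2n}$ set
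\[
u_0=\sum_lb_{jl}\cos(l\pi y)\frac{\sinh\kappa_l(x-x_j)}{\kappa_l},\qquad\kappa_l^2=l^2\pi^2-\mu.
\]
This solution has Cauchy data $(0,g_j)$ on $\{x=x_j\}$, and $C^2$ norm at most $\exp(K^C)$. Let $N$ be the union of the strips $|x-x_j|\le\frac1{8n}$ in $\overline P$. By interior estimates and the implicit function theorem, there is an absolute $C_2$ such that any source solution with sources outside $N$ and $\|u-u_0\|_{L^2(N)}\le\exp(-K^{C_2})$ is pinned.

For $0\le j\le n$ choose $z_j\in I$ within $\frac1{100n}$ of $(j/n,0)$. Let $f\in L^2(N)$ have norm $1$ and be orthogonal to $\pa_\xi^l\mathcal G_\xi|_{\xi=z_j}$ for all $j$ and all $0\le l<J$. Since $\mu$ is at distance at least $1$ from the spectrum, $\zeta=\mathcal Rf$ satisfies $\|\zeta\|_\infty\le C\|\zeta\|_{H^2}\le C\mu$. After even reflections, $\zeta$ solves the homogeneous equation in the strips $|x-j/n|<\frac3{8n}$.

At $z_j$, the tangential derivatives of $\zeta$ of order less than $J$ vanish. By the Neumann condition and the equation, so do all its derivatives of order less than $J$. Analyticity gives $|\zeta|\le C\mu2^{-J}$ on $B(z_j,c/n)$. Now apply the three circles inequality along a chain of $Cn$ discs of radius $c/n$. Its constants are absolute because $\sqrt\mu\le n$. We obtain
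\[
|\zeta|\le C\mu\exp(-e^{-Cn}J)\qquad\text{on }P\cap\{|x-j/n|\le\tfrac1{8n}\}.
\]
Let $\chi(x)$ be a cutoff that vanishes near each $j/n$ and equals $1$ outside these last strips. Then
\[
\Big|\int fu_0\Big|=\Big|\int\zeta\,(\Delta+\mu)(\chi u_0)\Big|\le\exp(K^C-e^{-Cn}J).
\]
By duality, this bounds the distance in $L^2(N)$ from $u_0$ to the span of the chosen derivatives of $\mathcal G_\xi$. Take $J=\lceil e^{C_3n}\rceil$ with $C_3$ large. Finally, replace the derivatives by difference quotients on $J$ points close to each $z_j$.
\end{proof}

\begin{lem}\label{lem:generic}
A pinned source solution can be made pinned and regular by perturbing its coefficients and adding at most three sources.
\end{lem}

\begin{proof}
For $x\in\overline P$, the function $\xi\mapsto\mathcal G_\xi(x)$ has at most countably many zeros. This follows from the symmetry of the Green function, analyticity and uniqueness in the Cauchy problem. The zero set of one Green function is a countable union of points and analytic arcs. Choose a second that does not vanish identically on any of these arcs. The two have countably many common zeros, and we choose a third that vanishes at none of them. The three poles can be taken away from the arcs $\mathcal C_j$.

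After adding these poles, $u(x)$ is a nonzero linear function of the coefficients for every $x\in\overline P$ other than a source. Apply the parametric Sard theorem to $P$, to its sides and to its vertices. It shows that almost every choice of coefficients is regular.
\end{proof}

\subsection{Attaching the resonators}

\begin{prop}\label{prop:comb}
Let $u$ be a regular pinned source solution with $M$ sources, $n$ arcs and $\nu$ nodal domains. For all small $\delta>0$ there is a polygon $\Omega_\delta\supset P$, with $\Omega_\delta\setminus P$ contained in a compact subset of $I\times[0,1)$ and of area $O(\delta)$, such that:
\begin{enumerate}
\item $\mu=\mu_\nu(\Omega_\delta)$ is a simple Courant sharp Neumann eigenvalue, and $\nu\le M+n+1$;
\item its eigenfunction $u_\delta$, suitably normalized, tends to $u$ in $C^1$ near the zero set of $u$ in $\overline P$;
\item $\int_{\Omega_\delta\setminus P}\phi^2\le3\mu^{-1}\|\phi\|^2_{H^1(\Omega_\delta)}$ for all $\phi\in H^1(\Omega_\delta)$.
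\end{enumerate}
\end{prop}

\begin{proof}
In this proof, constants may depend on $P$, $\mu$ and $u$.

\emph{Step 1: weighted combs.} Group the sources according to the nodal domain they border. In the $i$-th group the coefficients have a common sign $\varsigma_i$. By planarity, different groups do not interlace along $I$. So we can choose disjoint combs $T_i$, each made of a bar $[\alpha,\beta]\times\{d\}$ and of teeth $\{\xi_s\}\times[0,d]$, with $\alpha<\xi_s<\beta$, over the sources of the $i$-th group. A group nested inside another receives a lower bar. We take $d<\frac12$ and $kd<\frac\pi2$, where $k=\sqrt\mu$.

On the bar of a given comb set
\[
F(x)=\cos(kd)\sum_{\xi_s<x}|c_s|-b(x-\alpha),\qquad f=\exp\Big(\frac\mu b\int_\alpha^xF\Big),\qquad\omega=\frac b{\mu f},
\]
where $b>0$ is chosen so that $F(\beta)=0$. Write $f_s$ for the value of $f$ at $(\xi_s,d)$. On the $s$-th tooth set
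\[
f=f_s\frac{\sin ky}{\sin kd},\qquad\omega=\frac{|c_s|\sin kd}{kf_s}.
\]
Then $\omega f'=F$ on the bar and $\omega f'=|c_s|\cos ky$ on the tooth. Integrating by parts, for every continuous piecewise $H^1$ function $g$,
\begin{equation}\label{e:comb}
\int_{T_i}\omega(f'g'-\mu fg)=-\sum_s|c_s|\,g(\xi_s,0).
\end{equation}
As $f$ is positive except at the feet, it is the ground state of the weighted comb with Dirichlet conditions at the feet. Its eigenvalue is $\mu$.

Now multiply the weight on the bar by $t_i\in[1-\eta,1+\eta]$. Let $\lambda_i(t_i)$ be the first eigenvalue, and $f_{t_i}$ a continuous family of ground states with $f_1=f$. For $g=f$, the bar contributes $-\cos(kd)\sum|c_s|f_s<0$ to \eqref{e:comb}, so $\lambda_i'(1)<0$. Fix $\eta$ so small that $\lambda_i(t_i)-\mu$ has the sign of $1-t_i$, that $\lambda_i\ge\mu/2$, and that the second eigenvalue stays above some $\mu'>\mu$.

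\emph{Step 2: thickening.} Replace $T_i$ by the union $A_i$ of
\[
\{\alpha<x<\beta,\ d<y<d+\delta t_i\omega(x)\}\quad\text{and the necks}\quad\{|x-\xi_s|<\tfrac12\delta\omega,\ 0\le y\le d\}.
\]
Let $\Omega_{\delta,t}=P\cup\bigcup A_i$, with form $Q(\phi)=\int|\nabla\phi|^2-\mu\phi^2$. Define $e_i$ to be $f_{t_i}(y)$ on the necks of $A_i$, $f_{t_i}(x)$ on its bar, and zero elsewhere. Within distance $O(\delta)$ of each junction we modify it on the bar, keeping its slope bounded, so that it is constant across the neck. Then $e_i$ is Lipschitz, and both $\|e_i\|_2^2$ and $\|e_i\|_{H^1}^2$ are comparable to $\delta$.

We use the usual thin domain limit (compare \cite{Ar,KZ}). Let $\delta\to0$, let $t$ converge, and let $\phi_\delta$ be bounded in $H^1(\Omega_{\delta,t})$. Stretch each bar and neck to unit thickness. Then $\delta^{1/2}\phi_\delta$ is bounded in $H^1$, with transverse derivative $O(\delta)$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a function $g$ on $T_i$. By the Poincar\'e inequality, the cross-sectional means of $\phi_\delta$ next to a junction differ by $O(1)$, so $g$ is continuous. By the trace embedding $H^1(P)\subset L^4(I)$, the mean over a foot is $O(\delta^{-1/4})$, so $g$ vanishes at the feet.

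Arguing by contradiction along such sequences, we obtain three estimates, uniformly in $t$. The bound $\lambda_i\ge\mu/2$ gives (3). The eigenvalue equation on $T_i$ gives
\begin{equation}\label{e:quasi}
Q(e_i,\phi)=(\lambda_i(t_i)-\mu)\langle e_i,\phi\rangle+o(\delta^{1/2})\|\phi\|_{H^1}.
\end{equation}
On $\mathcal W=\{\phi:\langle\phi,e_i\rangle=0\text{ for all }i\}$, the gap $\mu'>\mu$ gives
\begin{equation}\label{e:gap}
Q(\phi)\ge Q_P(\phi)+c\sum_i\|\phi\|_{H^1(A_i)}^2-o(1)\|\phi\|_{H^1}^2.
\end{equation}

\emph{Step 3: an exact eigenfunction.} For small $\delta$, the map $\mathcal W\to\mathcal W^*$ defined by $Q$ has a uniformly bounded inverse. Otherwise there are $\phi_\delta\in\mathcal W$ of unit $H^1$ norm with $Q(\phi_\delta,\cdot)\to0$ in $\mathcal W^*$. Subtracting multiples of the $e_i$ from a smooth function on $\R^2$ gives an element of $\mathcal W$ that is unchanged on $P$ and has norm $O(\delta^{1/2})$ on the combs. Testing with these shows that any weak limit of $\phi_\delta$ on $P$ solves the Neumann problem, and so is zero. Then \eqref{e:gap} gives $\liminf Q(\phi_\delta)>0$, a contradiction.

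There is therefore a unique $v\in\mathcal W$ such that
\[
u_\delta=\delta^{-1}\sum_i\varsigma_ie_i+v
\]
is $Q$-orthogonal to $\mathcal W$. By \eqref{e:quasi}, $\|v\|_{H^1}=o(\delta^{-1/2})$ and
\[
\varsigma_iQ(u_\delta,e_i)=(\lambda_i(t_i)-\mu)\,\delta^{-1}\|e_i\|_2^2+o(1).
\]
For fixed $\delta$ the left side is continuous in $t$, as one sees by stretching the bars to a fixed thickness. It has opposite signs on the faces $t_i=1\pm\eta$. By the Poincar\'e--Miranda theorem, it vanishes for all $i$ at some $t=t(\delta)$, and necessarily $t_i(\delta)\to1$. On $\Omega_\delta=\Omega_{\delta,t(\delta)}$, the function $u_\delta$ is a Neumann eigenfunction with eigenvalue $\mu$.

\emph{Step 4: convergence.} Let $\|\psi\|_{L^4(P)}\le1$ and $\zeta=\mathcal R\psi$. Near the sources, $\zeta$ is bounded in $C^1$. Extend it by $\zeta(x,0)(1-y/d)$ to the necks and by zero to the bars. The extension has $H^1$ norm $O(\delta^{1/2})$ on the combs, so its pairing with $v$ there is $o(1)$. From $Q(u_\delta,\zeta)=0$ and \eqref{e:comb},
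\[
\int_Pu_\delta\psi=Q_P(u_\delta,\zeta)=\sum_sc_s\zeta(\xi_s)+o(1)=\int_Pu\psi+o(1),
\]
uniformly in $\psi$. So $u_\delta\to u$ in $L^{4/3}(P)$, and elliptic estimates give (2).

\emph{Step 5: the index.} Since $u$ is regular, $u_\delta$ has nodal curves close in $C^1$ to those of $u$. Each comb is attached to a single nodal domain of $u$. These curves therefore cut $\Omega_\delta$ into exactly $\nu$ regions, each containing at most one comb. Let $S$ be spanned by the restrictions of $u_\delta$ to these regions. Its $Q$-orthogonal space $S^\perp$ contains $S$, and has codimension at most $\nu-1$ because $u_\delta\in S$.

Let $\phi\in S^\perp$. As $\langle u_\delta,e_i\rangle\ne0$, there is $\phi_0\in S$ with $\phi-\phi_0\in\mathcal W$. The nodal arc near $\mathcal C_j$ divides $\Omega_\delta$ into two unions of regions, so its flux functional vanishes on $S^\perp$. Since $u$ is pinned, \eqref{e:gap} gives
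\[
Q(\phi)=Q(\phi-\phi_0)\ge c\|\phi-\phi_0\|_{H^1}^2.
\]
Thus $\ind Q\le\nu-1$ and $\ker Q\subset S$. Unique continuation shows that $\mu$ is simple. By Lemma \ref{lem:def}, $\nu\le\nu(u_\delta)\le\ind Q+1$, so equality holds throughout. Finally, $Q$ is positive on the subspace of $\mathcal W$ where the $n$ flux functionals vanish. Hence $\ind Q\le M+n$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

For (1), apply Lemma \ref{lem:generic} and Proposition \ref{prop:comb} to the solution of Lemma \ref{lem:square}. The resulting domain consists of the unit square and finitely many bars joined to it by straight necks, so it is a chain domain. It has the Courant sharp eigenvalue $\mu=\mu_m$, with $m\le e^{C\mu}$, and $\mu$ can be arbitrarily large.

For (2), let $\Omega_0$ be the square and $I_0$ its top side. Given a polygon $\Omega_{n-1}$ with a free segment $I_{n-1}$, choose a large $\mu^{(n)}$ outside its spectrum. Apply Lemmas \ref{lem:runge} and \ref{lem:generic} and Proposition \ref{prop:comb} on the left half of $I_{n-1}$. We obtain $\Omega_n$, with $|\Omega_n\setminus\Omega_{n-1}|\le3/\mu^{(n)}$, on which $\mu^{(n)}=\mu_{m_n}(\Omega_n)$ is simple. Its eigenfunction has nonsingular nodal curves in $\overline{\Omega}_{n-1}$ that cut $\Omega_n$ into $m_n$ regions. Let $I_n$ be a segment, compactly contained in the right half of $I_{n-1}$, whose closure avoids these curves. It is free for $\Omega_n$.

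We claim that there is $\eta_n>0$ with the following property. Suppose that $\Omega'$ is a domain with discrete Neumann spectrum, that $\Omega_n\subset\Omega'\subset\Omega_n\cup(I_n\times[0,1))$, and that for some $\eta\le\eta_n$,
\begin{equation}\label{e:tail}
|\Omega'\setminus\Omega_n|\le\eta,\qquad\int_{\Omega'\setminus\Omega_n}\phi^2\le\eta\|\phi\|_{H^1(\Omega')}^2\quad\text{for all }\phi.
\end{equation}
Then $\mu_{m_n}(\Omega')$ is Courant sharp and within $1$ of $\mu^{(n)}$.

Indeed, take a sequence of such domains with $\eta\to0$. Extending eigenfunctions of $\Omega_n$ to $H^1(\R^2)$ gives $\limsup\mu_j(\Omega')\le\mu_j(\Omega_n)$ for each $j$. By \eqref{e:tail}, orthonormal eigenfunctions of $\Omega'$ converge along a subsequence, in $L^2(\Omega_n)$ and weakly in $H^1(\Omega_n)$, to orthonormal eigenfunctions of $\Omega_n$. So the eigenvalues converge. By simplicity, so does the $m_n$-th eigenfunction, up to sign. Near the nodal curves above, the two domains coincide and the convergence is in $C^1$, so these curves persist. They still cut $\Omega'$ into $m_n$ regions, because $I_n$ borders only one region. Courant's theorem proves the claim.

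Now choose the $\mu^{(n)}$ inductively so that $\sum_{l>n}3/\mu^{(l)}\le\min(\eta_n,2^{-n})$ for every $n\geq1$, and let $\Omega=\bigcup_n\Omega_n$. This is a bounded domain. By Proposition \ref{prop:comb}(3), it satisfies \eqref{e:tail} for every $n$, with $\eta=\min(\eta_n,2^{-n})$. Since each $\Omega_n$ is Lipschitz, it follows that $H^1(\Omega)$ embeds compactly in $L^2(\Omega)$. So the Neumann spectrum of $\Omega$ is discrete. By the claim, $\mu_{m_n}(\Omega)$ is Courant sharp for every $n$, and these eigenvalues tend to infinity. \qed

\begin{thebibliography}{99}

\bibitem{Ar} J.~M. Arrieta, Rates of eigenvalues on a dumbbell domain. Simple eigenvalue case, \emph{Trans. Amer. Math. Soc.} 347 (1995), 3503--3531.

\bibitem{BCM} T. Beck, Y. Canzani and J.~L. Marzuola, Uniform upper bounds on Courant sharp Neumann eigenvalues of chain domains, arXiv:2305.16452.

\bibitem{BCM2} T. Beck, Y. Canzani and J.~L. Marzuola, Eigenfunction asymptotics and nodal domain estimates for dumbbell domains, arXiv:2609.31856.

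\bibitem{BH} P. B\'erard and B. Helffer, The weak Pleijel theorem with geometric control, \emph{J. Spectr. Theory} 6 (2016), 717--733.

\bibitem{vdBG} M. van den Berg and K. Gittins, On the number of Courant-sharp Dirichlet eigenvalues, \emph{J. Spectr. Theory} 6 (2016), 735--745.

\bibitem{BCCM} G. Berkolaiko, Y. Canzani, G. Cox and J.~L. Marzuola, Stability of spectral partitions and the Dirichlet-to-Neumann map, \emph{Calc. Var. Partial Differential Equations} 61 (2022).

\bibitem{BKS} G. Berkolaiko, P. Kuchment and U. Smilansky, Critical partitions and nodal deficiency of billiard eigenfunctions, \emph{Geom. Funct. Anal.} 22 (2012), 1517--1540.

\bibitem{Bo} J. Bourgain, On Pleijel's nodal domain theorem, arXiv:1308.4422.

\bibitem{CL} P. Charron and C. L\'ena, Pleijel's theorem for Schr\"odinger operators, arXiv:2105.12450.

\bibitem{Ch} S.-Y. Cheng, Eigenfunctions and nodal sets, \emph{Comment. Math. Helv.} 51 (1976), 43--55.

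\bibitem{CJM} G. Cox, C.~K.~R.~T. Jones and J.~L. Marzuola, Manifold decompositions and indices of Schr\"odinger operators, \emph{Indiana Univ. Math. J.} 66 (2017), 1573--1602.

\bibitem{DFV} N. De Ponti, S. Farinelli and I.~Y. Violo, Pleijel nodal domain theorem in non-smooth setting, \emph{Trans. Amer. Math. Soc. Ser. B} 11 (2024), 1138--1182.

\bibitem{Do} R.-T. Dong, Nodal sets of eigenfunctions on Riemann surfaces, \emph{J. Differential Geom.} 36 (1992), 493--506.

\bibitem{EP} A. Enciso and D. Peralta-Salas, Submanifolds that are level sets of solutions to a second-order elliptic PDE, \emph{Adv. Math.} 249 (2013), 204--249.

\bibitem{FH} R.~L. Frank and B. Helffer, Pleijel's theorem for a class of degenerate elliptic operators, arXiv:2606.04951.

\bibitem{GM} J.~B. Garnett and D.~E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem{GHLS} K. Gittins, A. Hassannezhad, C. L\'ena and D. Sher, Nodal counts for the Robin problem on Lipschitz domains, arXiv:2411.11427.

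\bibitem{GL} K. Gittins and C. L\'ena, Upper bounds for Courant-sharp Neumann and Robin eigenvalues, \emph{Bull. Soc. Math. France} 148 (2020), 99--132.

\bibitem{Ha} W.~K. Hayman, The local growth of power series: a survey of the Wiman--Valiron method, \emph{Canad. Math. Bull.} 17 (1974), 317--358.

\bibitem{KZ} P. Kuchment and H. Zeng, Convergence of spectra of mesoscopic systems collapsing onto a graph, \emph{J. Math. Anal. Appl.} 258 (2001), 671--700.

\bibitem{Le} C. L\'ena, Pleijel's nodal domain theorem for Neumann and Robin eigenfunctions, \emph{Ann. Inst. Fourier} 69 (2019), 283--301.

\bibitem{NPS} F. Nazarov, L. Polterovich and M. Sodin, Sign and area in nodal geometry of Laplace eigenfunctions, \emph{Amer. J. Math.} 127 (2005), 879--910.

\bibitem{NS} Yu. Netrusov and Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries, \emph{Comm. Math. Phys.} 253 (2005), 481--509.

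\bibitem{Pl} \AA. Pleijel, Remarks on Courant's nodal line theorem, \emph{Comm. Pure Appl. Math.} 9 (1956), 543--550.

\bibitem{Po} I. Polterovich, Pleijel's nodal domain theorem for free membranes, \emph{Proc. Amer. Math. Soc.} 137 (2009), 1021--1024.

\end{thebibliography}

\end{document}
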